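\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\gs}{\mathsf{GS}}
\newcommand{\src}{\mathrm{src}}
\newcommand{\snk}{\mathrm{snk}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\din}{\delta_{\mathrm{in}}}
\newcommand{\dout}{\delta_{\mathrm{out}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Route}{\textup{\textsc{Route}}}
\newcommand{\Cross}{\textup{\textsc{Cross}}}

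\title{Polylogarithmic Approximation for Robust $s$-$t$ Path\\ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the robust $s$-$t$ path problem, a directed graph on $n$ vertices carries $k$ nonnegative cost functions, and we look for an $s$-$t$ path whose largest cost is as small as possible. Li, Xu and Zhang gave an $O(\log n\log k)$-approximation in quasi-polynomial time and asked whether a polylogarithmic ratio is possible in polynomial time. The best polynomial-time ratio so far is $O(n^{\eps}\log k)$ for fixed $\eps>0$, due to Bamas, Li and Rohwedder.

We answer the question with a randomized polynomial-time $O(\log^4 n\,\log\log n\,\log k)$-approximation for all directed graphs. The algorithm rounds a flow linear program strengthened by cut constraints. Its main ingredient is a way to condition a flow on its starting vertex while almost preserving these constraints. We also obtain polynomial-time polylogarithmic approximations for $\ell_p$-shortest path, for every $p$, and for robust bipartite perfect matching.
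\end{abstract}

\section{Introduction}

A route through a network is often judged by several cost functions at once. They may describe traffic scenarios, resources that the route consumes, or agents who have to share it. The robust $s$-$t$ path problem, introduced by Yu and Yang~\cite{YY}, asks for a path that minimizes the largest of these $k$ costs.

The problem has an FPTAS when $k$ is constant~\cite{PY,ABV}. For unrestricted $k$, Kasperski and Zieli\'nski proved hardness $\log^{1-\eps}k$~\cite{KZ09}. They later obtained the ratio $\widetilde O(\sqrt n)$ from the flow LP, which essentially matches its integrality gap~\cite{KZ18}. Li, Xu and Zhang~\cite{LXZ} wrote an LP over the tree of all recursive choices of midpoints and obtained an $O(\log n\log k)$-approximation in time $n^{O(\log n)}$. Carlson, Makarychev and Mosenzon~\cite{CMM} showed that this ratio is nearly optimal: unless $\mathrm{NP}\subseteq\bigcap_{\delta>0}\mathrm{DTIME}(2^{n^\delta})$, no deterministic quasi-polynomial-time algorithm has ratio $o(\log^2n/(\log\log n)^4)$.

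Much less is known in polynomial time. Polylogarithmic ratios are available for graphs of bounded treewidth~\cite{LXZ}. For general graphs, Bamas, Li and Rohwedder~\cite{BLR} achieve $O_\eps(n^\eps\log k)$ in time $n^{O(1/\eps)}\mathrm{poly}(k)$. Whether a polylogarithmic ratio is possible in polynomial time is the first open question of~\cite{LXZ}; see~\cite{TV,CMM2} for recent accounts of its status.

\subsection{Our Contributions}

We show that the answer is yes. Throughout, logarithms are binary, $n\ge4$, $k\ge2$, and costs are rational.

\paragraph{The Robust $s$-$t$ Path Problem.}
The input consists of a directed graph $G=(V,E)$ with $n$ vertices, terminals $s,t\in V$ with $t$ reachable from $s$, and costs $c_1,\dots,c_k:E\to\mathbb{R}_{\ge0}$. Write $c_i(\cP)=\sum_{e\in\cP}c_i(e)$. We want an $s$-$t$ path $\cP$ minimizing $\max_i c_i(\cP)$, and we denote the minimum by $\opt$.

\paragraph{Main Result 1 (Theorem~\ref{thm:main}).}
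Robust $s$-$t$ path has an $O(\log^4n\,\log\log n\,\log k)$-approximation that runs in expected polynomial time on every directed graph.

\medskip
No ratio of the form $n^{o(1)}\mathrm{polylog}\,k$ was known in polynomial time. Our ratio is larger than the quasi-polynomial-time ratio of~\cite{LXZ} by a factor $O(\log^3n\log\log n)$, and we have not been able to remove this factor.

\paragraph{Main Result 2 (Theorem~\ref{thm:round}).}
A unit $s$-$t$ flow that satisfies a natural family of cut constraints can be rounded, in expected polynomial time, to a random path with exactly the same edge marginals. On an event of probability at least $3/4$, each cost of the path has an exponential tail at scale $O(\log^4n\log\log n)$.

\medskip
All our algorithms rest on this rounding. It implies that the cut constraints reduce the integrality gap of the flow LP from polynomial to polylogarithmic.

\paragraph{Main Result 3 (Theorem~\ref{thm:lp}).}
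For every $p\in[1,\infty]$, the $\ell_p$-shortest path problem has a randomized polynomial-time $\mathrm{polylog}(nk)$-approximation.

\medskip
Here the objective is the $\ell_p$-norm of $(c_1(\cP),\dots,c_k(\cP))$. The earlier polylogarithmic algorithms for general graphs~\cite{MOT,CMM2} have better ratios, but they take quasi-polynomial time even for $p=2$.

\paragraph{Main Result 4 (Theorem~\ref{thm:matching}).}
Robust bipartite perfect matching has a $\mathrm{polylog}(nk)$-approximation that runs in expected polynomial time.

\medskip
Li, Xu and Zhang asked for such a ratio in quasi-polynomial time. Bamas, Li and Rohwedder~\cite{BLR} provided it by reducing the problem to robust paths. We follow their reduction and use our path algorithm.

\subsection{Other Related Works}

\paragraph{From Quasi-Polynomial to Polynomial Time.}
The framework of~\cite{BLR} covers both robust paths and Directed Steiner Tree. For the latter, polynomial-time polylogarithmic approximations have now been ruled out under complexity assumptions~\cite{HY,APV}. A speed-up therefore has to exploit something specific to paths, and we exploit that fractional paths are flows.

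For directed submodular orienteering, the quasi-polynomial-time algorithm of Chekuri and P\'al~\cite{CP} was recently followed by polynomial-time algorithms with subpolynomial~\cite{Roh} and logarithmic~\cite{GSO} ratios. There a walk has value even if only a small part of it collects reward, whereas a robust path must be cheap throughout. We know of no reduction from our problem to that one, and we do not use those results.

\paragraph{Sources of the Techniques.}
The recursion on midpoints comes from~\cite{LXZ}. Our cut constraints extend the subtree constraints of~\cite{LXZ} to arbitrary vertex sets, and their compact form is a single-commodity flow formulation in the style of Gavish and Graves~\cite{GG}. Adding a small drift at every time scale is the idea behind the unpredictable lattice paths of~\cite{BPP,HM}. Lemma~\ref{lem:signal} is a network analogue of the total variation flow and its energy identity~\cite{ABCM}. Hiding a counter under geometric noise is borrowed from differential privacy~\cite{DMNS}. The step from conditional expectations to exponential tails is Khas'minskii's argument~\cite{Kh}. From the literature the proofs need only Brouwer's fixed point theorem, Hoeffding's inequality, and standard facts on flows and linear programming.

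\subsection{Roadmap}

Section~\ref{sec:lp} defines the relaxation and states the rounding theorem. Section~\ref{sec:general} proves that theorem and the main result. Sections~\ref{sec:norms} and~\ref{sec:matching} treat $\ell_p$-norms and matchings.

\section{The Cut-LP}\label{sec:lp}

Let $\gs>0$ be a guess of $\opt$. Delete every edge that has some cost larger than $\gs$, and divide all costs by $\gs$. Let $L=2^h$ satisfy $n\le L<2n$. The \emph{layered graph} $D$ has layers $V_0,\dots,V_L$, each a copy of $V$. For each remaining edge $(u,v)$ and each $\tau<L$, it has an edge with the same costs from the copy of $u$ in $V_\tau$ to the copy of $v$ in $V_{\tau+1}$. Consecutive copies of $t$ are joined by edges of cost zero.

In $D$, the names $s$ and $t$ refer to the copy of $s$ in $V_0$ and the copy of $t$ in $V_L$. An $s$-$t$ path of $G$ on the remaining edges gives an $s$-$t$ path of $D$ with the same costs. Conversely, an $s$-$t$ path of $D$ gives a walk in $G$, and hence a path whose costs are no larger.

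For a vertex set $S$, let $\dout(S)$ and $\din(S)$ be the sets of edges that leave and enter it. For edge weights $y$, put
\[
c_i(y)=\sum_e c_i(e)y_e,\qquad c_i(y;S)=\sum_{e=(u,v):\,u\in S}c_i(e)y_e .
\]
The relaxation is the following feasibility problem.
\begin{equation}\tag{Cut-LP}\label{cutlp}
\begin{aligned}
&x\text{ is a unit $s$-$t$ flow in }D,\\
&c_i(x;S)\le x(\dout(S))\qquad\forall i\in[k],\ \forall S\subseteq V_0\cup\dots\cup V_{L-1}.
\end{aligned}
\end{equation}
A path with all costs at most $1$ is feasible: if it meets $S$, then it pays at most $1$ there and leaves $S$ at least once. So \eqref{cutlp} is feasible whenever $\gs\ge\opt$. Taking $S=V_0\cup\dots\cup V_{L-1}$ gives $c_i(x)\le1$. Observation~\ref{obs:basic}(d) below gives an equivalent LP of polynomial size.

\begin{theorem}\label{thm:round}
There is $\alpha=O(\log^4n\log\log n)$, with $\alpha\ge1$, for which the following holds. Given $D$, any costs $c_1,\dots,c_k:E(D)\to[0,1]$ and a rational solution $x$ of \eqref{cutlp}, one can sample an $s$-$t$ path $\cP$ of $D$ in expected polynomial time so that
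\begin{enumerate}
\item[(i)] $\Pr[e\in\cP]=x_e$ for every edge $e$;
\item[(ii)] there is an event $\cE$ with $\Pr[\cE]\ge3/4$ such that, for all $i\in[k]$ and all integers $r\ge1$,
\[
\Pr[\cE\text{ and }c_i(\cP)\ge3r\alpha]\le2^{-r}c_i(x)/\alpha .
\]
\end{enumerate}
\end{theorem}

Informally, the cut constraints say that the flow is able to leave any expensive region quickly. The ordinary random walk along $x$ need not do so. If the flow moves left and right on a line at equal rates, it can cross an interval of width $W$ in $W$ steps, but the random walk takes about $W^2$ steps. Our rounding therefore uses memory.

\section{General Graphs}\label{sec:general}

In this section we prove Theorem~\ref{thm:round} and deduce the main theorem.

\begin{theorem}\label{thm:main}
There is a randomized algorithm for robust $s$-$t$ path on directed graphs that runs in expected polynomial time and always returns a path $\cP$ with
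\[
\max_i c_i(\cP)\le O(\log^4n\,\log\log n\,\log k)\cdot\opt .
\]
\end{theorem}

\paragraph{Algorithmic Framework.}
We sample the path by recursively halving the interval of layers. Each recursive call receives a flow and a starting vertex. It decomposes the flow into one flow for each possible starting vertex and continues with only one of them. So the conditional solutions, which the LP of~\cite{LXZ} stores in advance, are built only when they are needed.

A conditional flow may violate the cut constraints. We repair this by spreading it over several copies of the graph, called sheets, and counting a move to the next sheet as leaving the current one. The sheet index never decreases along the flow, so its range bounds the number of repairs on any route, under any later conditioning. We show that revealing one noisy bit about the starting vertex loses a factor $1+O(\eps)$ in the constraints and adds $O(\eps^{-1}\log\eps^{-1})$ sheets. A branch of the recursion reveals $O(\log^2n)$ bits, so we can take $\eps^{-1}=\Theta(\log^2n)$.

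\subsection{Basic Concepts}

Let $I=[a,b]$ with integers $0\le a<b\le L$, and let $R\ge0$ be an integer. The vertices of the graph $D_I^R$, called \emph{states}, are the pairs $u=(v,\theta)$ with $v\in V_a\cup\dots\cup V_b$ and $\theta\in\{0,\dots,R\}$. We write $\theta(u)=\theta$. The states with a given $\theta$ form a \emph{sheet}. Each sheet has a copy $(e,\theta)$ of every edge $e$ of $D$ between the layers $a,\dots,b$. These edges are \emph{horizontal} and keep their costs. There are also \emph{vertical} edges $(v,\theta)\to(v,\theta+1)$ of cost zero. The graph $D_I^R$ is acyclic.

For edge weights $f$, let $\dv f(u)=f(\dout(u))-f(\din(u))$. A \emph{flow} on $D_I^R$ is a vector $y\ge0$ with
\[
\dv y=\src_y-\snk_y ,
\]
where the supply $\src_y\ge0$ is supported on layer $a$ and the demand $\snk_y\ge0$ is supported on layer $b$. Its value is $|y|=\sum_u\src_y(u)$. Its projection to $D$ is $\bar y_e=\sum_\theta y_{(e,\theta)}$.

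\begin{definition}[Tame Flow]
A set of states is \emph{admissible} if it lies in one sheet and avoids layer $b$. A flow $y$ on $D_I^R$ is \emph{$\rho$-tame} if
\[
c_i(y;S)\le\rho\, y(\dout(S))
\]
for all $i\in[k]$ and all admissible $S$. Note that $\dout(S)$ contains every vertical edge with its tail in $S$.
\end{definition}

Sums of $\rho$-tame flows are $\rho$-tame. A solution of \eqref{cutlp} is a $1$-tame flow on $D_{[0,L]}^0$.

\begin{observation}\label{obs:basic}
Let $y$ be a flow on $D_I^R$. In (a)--(c), assume that $y$ is $\rho$-tame.
\begin{enumerate}
\item[(a)] $c_i(\bar y)\le\rho\bigl(|y|+\sum_u\theta(u)(\snk_y(u)-\src_y(u))\bigr)$.
\item[(b)] Let $a<m<b$. Let $y_{\rm left}$ be the restriction of $y$ to the edges whose tails lie before layer $m$, and let $y_{\rm right}$ be the rest. These are $\rho$-tame flows on $D^R_{[a,m]}$ and $D^R_{[m,b]}$, and the demand of the first is the supply of the second.
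\item[(c)] For every admissible $S$ and every nonnegative function $q$ on the states,
\[
\sum_{e=(u,v):\,u\in S}c_i(e)y_eq(u)\le\rho\Bigl(\sum_{e=(u,v)\in\dout(S)}y_eq(u)+\sum_{e=(u,v):\,u,v\in S}y_e\,(q(u)-q(v))_+\Bigr).
\]
\item[(d)] The flow $y$ is $\rho$-tame if and only if for each $i$ there are edge weights $0\le\gamma_i\le\rho y$ with the following property. At every state $u$ outside layer $b$, the $\gamma_i$-weight leaving $u$ exceeds the $\gamma_i$-weight entering $u$ horizontally by at least $c_i(y;\{u\})$.
\end{enumerate}
\end{observation}

\begin{proof}
(a) Add the constraints for the largest admissible set of each sheet. The horizontal edges leaving these sets carry $|y|$ in total. The total flow on all vertical edges is $\sum_u\theta(u)(\snk_y(u)-\src_y(u))$.

(b) An admissible set for either half is admissible for $I$, and its constraint involves the same edges.

(c) Apply tameness to $\{u\in S:q(u)>z\}$ and integrate over $z\ge0$.

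(d) Fix a sheet, and regard its last layer and all other sheets as one sink. By max-flow min-cut, the supplies $c_i(y;\{u\})$ can be routed to this sink within the capacities $\rho y$ exactly when all constraints of the sheet hold.
\end{proof}

\begin{definition}[Refinement]
Let $y$ be a flow on $D_I^R$. A finite family $(y^o)$ of flows on $D_I^{R+K}$ is a \emph{$K$-refinement} of $y$ if
\[
\sum_o\bar y^o=\bar y,\qquad\sum_o\src_{y^o}(v,\theta)=\src_y(v,\theta),\qquad\sum_o\snk_{y^o}(v,\theta)=\snk_y(v,\theta-K)
\]
for all states $(v,\theta)$ of $D_I^{R+K}$. Here $\src_y$ and $\snk_y$ are zero outside the sheets $0,\dots,R$.
\end{definition}

Replacing some members of a refinement by their sum gives a refinement. Replacing each member of a $K$-refinement by a $K'$-refinement of it gives a $(K+K')$-refinement.

\subsection{Splitting a Flow}

Suppose that the sources of a flow are labeled $+1$ or $-1$. The next lemma carries these labels along the flow, with a drift of size $\eps$ toward smaller values. Because of the drift, the quantity $d$ in \eqref{eq:g} contains a term that is linear in the change of the label. Plain averaging would give only the quadratic term, which is too weak for our purpose.

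\begin{lemma}\label{lem:signal}
Let $y$ be a flow on $D_I^R$, let $\sigma$ map the states to $\{-1,1\}$, and let $\eps>0$. There are numbers $\phi(u)\in[-1,1]$ for the states and $\chi_e\in[-1,1]$ for the edges such that, with the notation
\begin{align*}
f_e&=y_e\bigl(\phi(u)+\eps\chi_e\bigr),& g_e&=y_e\bigl(\phi(u)^2+2\eps\chi_e\phi(u)\bigr),\\
\Delta_e&=\phi(u)-\phi(v),& d(v)&=\sum_{e\in\din(v)}y_e\bigl(\Delta_e^2+2\eps|\Delta_e|\bigr)
\end{align*}
for edges $e=(u,v)$, the following identities hold at every state:
\begin{align}
\dv f&=\sigma\,\src_y-\phi\,\snk_y,\label{eq:f}\\
\dv g&=(2\sigma\phi-\phi^2)\,\src_y-\phi^2\,\snk_y-d.\label{eq:g}
\end{align}
\end{lemma}

\begin{proof}
Discard the edges with $y_e=0$ and the states that become isolated. They do not affect the identities, and we set $\phi$ and $\chi$ to zero on them.

Fix $\chi$ in the cube $[-1,1]^{\text{edges}}$. Equation \eqref{eq:f} at $v$ reads
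\[
\bigl(y(\dout(v))+\snk_y(v)\bigr)\phi(v)=\sigma(v)\src_y(v)+\sum_{e=(u,v)}y_e\bigl(\phi(u)+\eps\chi_e\bigr)-\eps\sum_{e\in\dout(v)}y_e\chi_e .
\]
The coefficient on the left is positive. Hence these equations determine a real function $\phi$ in topological order, and $\phi$ is an affine function of $\chi$. Map $\chi$ to the vector whose entry at $e$ is the point of $[-1,1]$ nearest to $\chi_e+\Delta_e$. This map is continuous, so by Brouwer's theorem it has a fixed point. At a fixed point, $\Delta_e>0$ forces $\chi_e=1$ and $\Delta_e<0$ forces $\chi_e=-1$. Thus
\begin{equation}\label{eq:sign}
\chi_e\Delta_e=|\Delta_e|\qquad\text{for every edge }e .
\end{equation}

Next we show that $|\phi|\le1$. Suppose $z=\max\phi>1$, and let $S$ be the set of states with $\phi=z$. Summing $\dv(f-zy)$ over $S$ gives
\[
(f-zy)(\dout(S))-(f-zy)(\din(S))=\sum_{v\in S}(\sigma(v)-z)\,\src_y(v).
\]
By \eqref{eq:sign}, $f_e-zy_e$ is positive on $\dout(S)$ and negative on $\din(S)$. So the left side is nonnegative, and it is positive if an edge enters $S$. The right side is nonpositive, and it is negative if $S$ has positive supply. The topologically first state of $S$ has an entering edge or positive supply, which is a contradiction. The bound $\phi\ge-1$ follows by negating $\sigma$, $\phi$ and $\chi$.

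Finally, fix a state $v$ and put $z=\phi(v)$. For every edge $e$ with tail $u$,
\[
g_e-2zf_e+z^2y_e=y_e\bigl((\phi(u)-z)^2+2\eps\chi_e(\phi(u)-z)\bigr).
\]
This is zero on the edges leaving $v$. On the edges entering $v$ it equals $y_e(\Delta_e^2+2\eps|\Delta_e|)$, by \eqref{eq:sign}. Therefore
\[
\dv g(v)=2z\dv f(v)-z^2\dv y(v)-d(v).
\]
Substituting \eqref{eq:f} and $\dv y=\src_y-\snk_y$ gives \eqref{eq:g}.
\end{proof}

Multiplying a tame flow by a function of $\phi$ creates the error term in Observation~\ref{obs:basic}(c). We pay for that term with vertical flow proportional to $d$. Identity \eqref{eq:g} lets us add this vertical flow without breaking conservation.

\begin{lemma}[Splitting]\label{lem:split}
Let $0<\eps\le1/4$, $N=\lceil8\eps^{-1}\ln(1/\eps)\rceil$ and $M=2N+1$. There is $\beta\in[1/16,1/8]$, depending only on $\eps$, for which the following holds. For every $\rho$-tame flow $y$ on $D_I^R$ and every map $\sigma$ from states to $\{-1,1\}$, there is an $M$-refinement $(y^o)_{o\in\{-1,1\}}$ of $y$ by $(1+3\eps)\rho$-tame flows with
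\[
\src_{y^o}(u)=\bigl(\tfrac12+o\beta\sigma(u)\bigr)\src_y(u).
\]
\end{lemma}

\begin{proof}
Take $\phi,\chi,f,g,d$ from Lemma~\ref{lem:signal}. We first build the two flows on $M+1$ copies of $D_I^R$, indexed by $j=0,\dots,M$, and then merge the copies.

\paragraph{The coefficients.}
For a constant $W_0>0$ to be chosen, set
\[
W_j=W_0(1+\eps/2)^{\min\{j,\,2N-j\}}\quad(0\le j\le M-1),\qquad W_{-1}=W_M=0,
\]
and let $B_j=W_j-W_{j-1}$ for $0\le j\le M$. Then $\sum_jB_j=0$. Define
\[
\begin{array}{lll}
U_j=4\eps W_j,&A_j=\eps W_j&\text{for the \emph{inner} indices }1\le j\le M-1,\\
U_j=2W_0/\eps,&A_j=0&\text{for the \emph{outer} indices }j\in\{0,M\}.
\end{array}
\]
We have $|B_j|\le\eps W_j/2$ for inner $j$ and $|B_j|=W_0$ for outer $j$. In both cases,
\begin{equation}\label{eq:pos}
A_j+3|B_j|\le U_j .
\end{equation}
Choose $W_0$ so that $\sum_jU_j=1/2$, and put $\beta=\sum_jA_j$. Since $\ln(1+\eps/2)\ge\eps/4$, we have $W_N\ge W_0/\eps^2$, so $\beta\ge\eps W_N\ge W_0/\eps$. From $1/2=4\beta+4W_0/\eps$ we now get $1/16\le\beta\le1/8$.

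\paragraph{The flows.}
Fix $o\in\{-1,1\}$. On the copy of an edge $e$ in the $j$-th copy of $D_I^R$, place the flow
\[
Y(e,j)=U_jy_e+oA_jf_e+B_jg_e .
\]
It is nonnegative by \eqref{eq:approx} below. For each state $u$ and each $j<M$, add a \emph{link} from $(u,j)$ to $(u,j+1)$ with flow $W_jd(u)\ge0$.

The links contribute $B_jd(u)$ to the divergence at $(u,j)$. This cancels the term $-B_jd(u)$ that comes from \eqref{eq:g}. By \eqref{eq:f} and \eqref{eq:g}, the total divergence at $(u,j)$ is therefore the supply minus the demand given by
\begin{align*}
\text{supply:}&\quad\bigl(U_j+oA_j\sigma(u)+B_j(2\sigma(u)\phi(u)-\phi(u)^2)\bigr)\,\src_y(u),\\
\text{demand:}&\quad\bigl(U_j+oA_j\phi(u)+B_j\phi(u)^2\bigr)\,\snk_y(u).
\end{align*}
Both are nonnegative by \eqref{eq:pos}. Summed over $j$, they give $(\frac12+o\beta\sigma(u))\src_y(u)$ and $(\frac12+o\beta\phi(u))\snk_y(u)$. Also $\sum_jY(e,j)=\frac12y_e+o\beta f_e$. Summing further over $o$ recovers $\src_y$, $\snk_y$ and $y$.

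\paragraph{The constraints within one copy.}
Define
\[
q_j(u)=\begin{cases}U_j+oA_j\phi(u)+B_j\phi(u)^2&\text{for inner }j,\\ U_j&\text{for outer }j.\end{cases}
\]
We claim that every edge $e=(u,v)$ satisfies
\begin{gather}
(1-\eps)\,y_eq_j(u)\le Y(e,j)\le(1+\eps)\,y_eq_j(u),\label{eq:approx}\\
|q_j(u)-q_j(v)|\le2\eps W_j|\Delta_e| .\label{eq:lip}
\end{gather}
For inner $j$ we have $A_j+2|B_j|\le2\eps W_j=U_j/2$. This gives \eqref{eq:lip} and $q_j\ge U_j/2$. Moreover,
\[
|Y(e,j)-y_eq_j(u)|=\eps y_e\bigl|\chi_e(oA_j+2B_j\phi(u))\bigr|\le\eps y_eU_j/2,
\]
which gives \eqref{eq:approx}. For outer $j$ the function $q_j$ is constant, and $|Y(e,j)-y_eU_j|\le(1+2\eps)W_0y_e\le\eps U_jy_e$. This proves the claim.

Let $S$ be admissible in $D_I^R$. By \eqref{eq:lip} and the definition of $d$,
\[
\sum_{e=(u,v):\,u,v\in S}y_e\,(q_j(u)-q_j(v))_+\le W_j\sum_{v\in S}d(v).
\]
Apply Observation~\ref{obs:basic}(c) to $y$ and $q_j$, and use \eqref{eq:approx} on both sides. Since $\frac{1+\eps}{1-\eps}\le1+3\eps$, we obtain
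\begin{equation}\label{eq:copy}
\sum_{e=(u,v):\,u\in S}c_i(e)Y(e,j)\le(1+3\eps)\rho\Bigl(\sum_{e\in\dout(S)}Y(e,j)+\sum_{v\in S}W_jd(v)\Bigr).
\end{equation}
The expression in parentheses is the flow that leaves the $j$-th copy of $S$, including the flow on links.

\paragraph{Merging the copies.}
Map $((v,\theta),j)$ to the state $(v,\theta+j)$ of $D_I^{R+M}$. Horizontal edges map to horizontal edges, while vertical edges and links map to vertical edges. Add up the flows on edges that have the same image.

Consider an admissible set $S_0\times\{\theta'\}$ of $D_I^{R+M}$. Sum \eqref{eq:copy} over all pairs $(\theta,j)$ with $\theta+j=\theta'$, taking $S=S_0\times\{\theta\}$. The left sides add up to the cost of the merged flow on this set. The edges and links on the right sides are distinct, and their images leave the set. So the merged flow is $(1+3\eps)\rho$-tame.

It remains to move the supplies and demands. Feed the supply that came from $((v,\theta),j)$ along vertical edges starting at $(v,\theta)$. Continue the demand that came from $((v,\theta),j)$ along vertical edges up to $(v,\theta+M)$. Extra vertical flow changes neither the costs nor the projection, and it can only increase the right side of a constraint. Call the result $y^o$. The sums computed above show that the two flows form an $M$-refinement with the stated supplies.
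\end{proof}

\subsection{LP Formulation}

Repeated splitting identifies the starting state with high probability.

\begin{lemma}[Pinning]\label{lem:pin}
Let $\eps$ and $M$ be as in Lemma~\ref{lem:split}, and let $T\ge1$ be an integer. Let $y$ be a nonzero $\rho$-tame flow on $D_I^R$, and let $F$ be the set of states of $D_I^R$ in the first layer. There is a $TM$-refinement $(y^w)_{w\in F}$ of $y$ by $(1+3\eps)^T\rho$-tame flows with
\[
\sum_{w\in F}\bigl(|y^w|-\src_{y^w}(w)\bigr)\le|F|\,e^{-T/512}\,|y| .
\]
\end{lemma}

\begin{proof}
Fix maps $\sigma_1,\dots,\sigma_T:F\to\{-1,1\}$, extended arbitrarily to other states. In round $l$, apply Lemma~\ref{lem:split} with $\sigma_l$ to every flow produced in the previous round. This gives a $TM$-refinement $(y^o)_{o\in\{-1,1\}^T}$ by $(1+3\eps)^T\rho$-tame flows, with
\[
\src_{y^o}(u)=\src_y(u)\prod_{l=1}^T\bigl(\tfrac12+o_l\beta\sigma_l(u)\bigr).
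\]
Let $w(o)$ be a state $w\in F$ that maximizes the score $\sum_lo_l\sigma_l(w)$, and put $y^w=\sum_{o:\,w(o)=w}y^o$. Draw $(u,o)$ with probability $\src_{y^o}(u)/|y|$. The sum in the statement equals $|y|\Pr[w(o)\ne u]$.

Now choose all signs $\sigma_l(w)$ independently and uniformly, and condition on $u$. The variables $o_l\sigma_l(u)$ are independent with mean $2\beta$. For each $w\ne u$, the variables $o_l\sigma_l(w)$ are independent with mean zero. If $w(o)\ne u$, then $u$ has score at most $\beta T$, or some $w\ne u$ has score at least $\beta T$. By Hoeffding's inequality, each of these $|F|$ events has probability at most $e^{-\beta^2T/2}\le e^{-T/512}$. Hence some choice of the signs satisfies the bound.
\end{proof}

The algorithm never computes the fixed points or the $2^T$ intermediate flows. They only certify that a linear program is feasible. With an absolute constant $C$, set
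\[
H=h+1,\qquad T=\lceil C\log n\rceil,\qquad\eps=\frac1{HT},\qquad K=TM,\qquad R^*=HK,
\]
where $M$ is as in Lemma~\ref{lem:split}. Also set
\[
\rho_\ell=(1+3\eps)^{\ell T},\qquad\eta=\frac1{2R^*},\qquad\zeta=\frac{\eta}{16L}.
\]
Then $\rho_\ell\le e^3<21$ for $\ell\le H$, and
\[
R^*=M/\eps=O(\eps^{-2}\log\eps^{-1})=O(\log^4n\log\log n).
\]
Since $R^*$ is polynomial in $T$ and $L<2n$, we can fix $C$ so large that $\eps\le1/4$ and $n(R^*+1)e^{-T/512}\le\zeta$ for all $n$.

Let $0\le\ell\le h$, let $y$ be a nonzero $\rho_\ell$-tame flow on $D_I^{\ell K}$, and let $F$ be the set of first-layer states of $D_I^{\ell K}$. By Lemma~\ref{lem:pin}, the following system is feasible.
\begin{equation}\tag{Pin-LP}\label{pinlp}
\begin{aligned}
&(y^w)_{w\in F}\text{ is a $K$-refinement of }y,\\
&y^w\text{ is $\rho_{\ell+1}$-tame}\qquad\forall w\in F,\\
&\textstyle\sum_{w\in F}\bigl(|y^w|-\src_{y^w}(w)\bigr)\le\zeta|y| .
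\end{aligned}
\end{equation}
By Observation~\ref{obs:basic}(d), it is a linear program in nonnegative variables, with polynomially many variables and constraints.

\subsection{Algorithm}

The rounding is given in Algorithm~\ref{alg:round}. It begins with the call $\Route(0,[0,L],x,(s,0))$. A call at depth $\ell$ receives an interval $I$ of length $2^{h-\ell}$, a $\rho_\ell$-tame flow $y$ on $D_I^{\ell K}$, and a state $u$ with positive supply. It extends $\cP$ across $I$ and returns a state in the last layer of $I$. Observation~\ref{obs:basic}(b) shows that the flows passed to the recursive calls have the required form.

\begin{algorithm}[htb]
\caption{Rounding a solution of \eqref{cutlp}}\label{alg:round}
\begin{algorithmic}[1]
\Procedure{Route}{$\ell,I,y,u$}
\State Compute a vertex solution $(y^w)$ of \eqref{pinlp} by a fixed deterministic method.
\State Draw $w$ with probability $\src_{y^w}(u)/\src_y(u)$.\label{line:draw}
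\State $(v,\theta)\gets\Cross(\ell,I,y^w,u)$.
\State \Return $(v,\theta-K)$.
\EndProcedure
\Statex
\Procedure{Cross}{$\ell,I,z,u$}
\If{$\ell=h$}
\State \parbox[t]{0.82\linewidth}{Walk from $u$. At a state $u'$, take an outgoing edge $e$ with probability $z_e/(z(\dout(u'))+\snk_z(u'))$, and stop with the remaining probability.\strut}
\State Append to $\cP$ the edge of $D$ below the only horizontal edge of the walk.
\State \Return the state where the walk stopped.
\Else
\State Cut $I$ at its midpoint into $I_{\rm left}$ and $I_{\rm right}$.
\State $u'\gets\Route(\ell+1,I_{\rm left},z_{\rm left},u)$.
\State \Return $\Route(\ell+1,I_{\rm right},z_{\rm right},u')$.
\EndIf
\EndProcedure
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}

We first check the marginals.

\begin{lemma}\label{lem:marg}
Run $\Route$ or $\Cross$ with a flow $y$ and a random starting state distributed as $\src_y/|y|$. Then each edge $e$ is appended with probability $\bar y_e/|y|$, and the returned state is distributed as $\snk_y/|y|$.
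\end{lemma}

\begin{proof}
We use induction from depth $h$ upward. For $\Cross$ at depth $h$, an induction in topological order shows that the walk uses each edge $e$ of the sheeted graph with probability $y_e/|y|$ and stops at $u'$ with probability $\snk_y(u')/|y|$.

For $\Cross$ at a smaller depth, the left call returns a state distributed as the normalized demand of $y_{\rm left}$. This is the normalized supply of $y_{\rm right}$, so the induction hypothesis applies to both calls.

In $\Route$, the pair $(u,w)$ has probability $\src_{y^w}(u)/|y|$. So $w$ has probability $|y^w|/|y|$, and given $w$, the state $u$ is distributed as $\src_{y^w}/|y^w|$. Apply the claim for $\Cross$ to each $y^w$ and use the three equations that define a refinement.
\end{proof}

In particular, a procedure started at any state of positive supply returns a state of positive demand. So all calls are well defined, and all sheet indices lie in $[0,R^*]$. Each call starts at the vertex of $D$ where $\cP$ currently ends, so $\cP$ is an $s$-$t$ path.

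From now on, a \emph{call} means a call of $\Route$. A call is \emph{good} if line~\ref{line:draw} draws $w=u$ and $\src_{y^w}(w)\ge(1-\eta)|y^w|$. Otherwise it is \emph{bad}. Let $\cE$ be the event that all calls are good.

\begin{lemma}\label{lem:good}
$\Pr[\cE]\ge3/4$.
\end{lemma}

\begin{proof}
Fix the interval of a call and condition on the draws made by its proper ancestors. These draws determine its input flow $y$. Its starting state is then distributed as $\src_y/|y|$. Indeed, this holds at the root. If it holds for a call, then after conditioning also on that call's draw $w$, the start is distributed as $\src_{y^w}/|y^w|$. This is the claim for the left child, and Lemma~\ref{lem:marg} gives the claim for the right child.

The last constraint of \eqref{pinlp} now gives $\Pr[w\ne u]\le\zeta$. It also shows that the flows $y^w$ with $\src_{y^w}(w)<(1-\eta)|y^w|$ have total value at most $\zeta|y|/\eta$. So the call is bad with probability at most $2\zeta/\eta=1/(8L)$. There are $2L-1$ calls.
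\end{proof}

Fix $i\in[k]$, and let $\cP_I$ be the part of $\cP$ in the interval $I$. The next lemma charges the cost of a good call to the increase of the sheet index.

\begin{lemma}\label{lem:call}
Suppose that a call on $I$ with starting state $u$ has just executed line~\ref{line:draw} and is good. Let $u'$ be the state that it will return. Conditioned on the whole execution so far,
\[
\E[c_i(\cP_I)]\le21\,\E\bigl[\theta(u')-\theta(u)+K+3\bigr].
\]
\end{lemma}

\begin{proof}
Let $z=y^u$ be the chosen flow and let $\pi=\src_z/|z|$. For $v$ in the support of $\pi$, consider a run of $\Cross$ with flow $z$ from $v$. Let $Q(v)\ge0$ be its expected $c_i$-cost, and let $Z(v)\le R^*$ be the expected value of the returned sheet index minus $\theta(v)$. The flow $z$ is $21$-tame. Lemma~\ref{lem:marg} and Observation~\ref{obs:basic}(a) give
\[
\pi(u)Q(u)\le\sum_v\pi(v)Q(v)\le21\Bigl(1+\sum_v\pi(v)Z(v)\Bigr)\le21\bigl(1+\pi(u)Z(u)+\eta R^*\bigr).
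\]
Since $\eta R^*=1/2$ and $\pi(u)\ge1/2$, it follows that $Q(u)\le21(Z(u)+3)$. The rest of the call uses fresh randomness, so its conditional expected cost is $Q(u)$. Finally, $Z(u)=\E[\theta(u')]+K-\theta(u)$.
\end{proof}

Let $e_\tau$ be the edge of $\cP$ from layer $\tau$ to layer $\tau+1$. Put $X_\tau=c_i(e_\tau)$ if no bad call has occurred before $e_\tau$ is appended, and put $X_\tau=0$ otherwise. For $\tau<L$, let $\cF_\tau$ be the history of the execution up to the moment just before the first call whose interval begins at $\tau$. Let $\cF_L$ be the entire history. Then $X_\tau\in[0,1]$, and $\cF_{\tau+1}$ determines $X_\tau$. Set $\alpha=84R^*$.

\begin{lemma}\label{lem:future}
For every $\tau<L$, we have $\E\bigl[\sum_{\tau'\ge\tau}X_{\tau'}\mid\cF_\tau\bigr]\le\alpha$.
\end{lemma}

\begin{proof}
At the moment that defines $\cF_\tau$, the remaining execution consists of calls on intervals $I_1,\dots,I_m$ that partition $[\tau,L]$ from left to right, with $m\le H$. For $\tau=0$ this is the root call. For $\tau>0$ these are the pending right children of the at most $h$ active calls.

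Let $\theta_l$ and $\theta_l'$ be the sheet indices at which the call on $I_l$ starts and returns. Between the calls on $I_l$ and $I_{l+1}$, some number $r_l$ of the active calls return, and each subtracts $K$. Thus $\theta_{l+1}=\theta_l'-r_lK$ and $\sum_lr_l\le h$.

Let $l^*\ge0$ be the largest index such that the calls on $I_1,\dots,I_{l^*}$ are good. This refers to these calls themselves and not to their descendants. The event $\{l\le l^*\}$ is determined once the call on $I_l$ has executed line~\ref{line:draw}. Every $X_{\tau'}$ that belongs to an interval $I_l$ with $l>l^*$ is zero. By Lemma~\ref{lem:call},
\[
\E\Bigl[\sum_{\tau'\ge\tau}X_{\tau'}\Bigm|\cF_\tau\Bigr]\le\sum_{l=1}^m\E\bigl[\mathbf 1_{l\le l^*}\,c_i(\cP_{I_l})\mid\cF_\tau\bigr]\le21\,\E\Bigl[\sum_{l\le l^*}(\theta_l'-\theta_l+K+3)\Bigm|\cF_\tau\Bigr].
\]
The last sum telescopes, and it is always at most $R^*+hK+H(K+3)\le4R^*$.
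\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Part (i) is Lemma~\ref{lem:marg} for the root call.

For part (ii), let $X=\sum_\tau X_\tau$. Then $X=c_i(\cP)$ on $\cE$, and $\E[X]\le c_i(x)$. Cut the sequence $X_0,X_1,\dots$ into consecutive blocks, closing a block as soon as its sum reaches $2\alpha$. Every block has sum less than $2\alpha+1\le3\alpha$, so $X\ge3r\alpha$ implies that at least $r$ blocks are closed.

By Markov's inequality, the first block is closed with probability at most $c_i(x)/(2\alpha)$. Each later block begins at a stopping time of $(\cF_\tau)$. By Lemma~\ref{lem:future} and Markov's inequality, it is closed with conditional probability at most $1/2$. Hence $\Pr[X\ge3r\alpha]\le2^{-r}c_i(x)/\alpha$. Together with Lemma~\ref{lem:good}, this proves (ii).

It remains to bound the running time. The algorithm solves $2L-1$ instances of \eqref{pinlp}, so we need only bound the size of the numbers in them. The coefficient matrix of each instance depends on the costs and the parameters, but not on $y$, which occurs only on the right-hand side. Suppose that all entries of $y$ have a common denominator $q$. By Cramer's rule, the entries of a vertex solution have a common denominator $qq'$, where $\log q'$ is bounded by a fixed polynomial in the input size. All these entries are at most $21$. So the bit length grows additively with the depth and stays polynomial. Each random choice has rational probabilities of polynomial bit length, and it can be sampled exactly in expected polynomial time.
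\end{proof}

\begin{corollary}\label{cor:budget}
Given $G$ and $\gs>0$, an algorithm with expected polynomial running time either reports correctly that $\opt>\gs$, or returns an $s$-$t$ path with all costs at most $3\alpha\lceil\log(4k)\rceil\,\gs$.
\end{corollary}

\begin{proof}
If \eqref{cutlp} is infeasible, then $\opt>\gs$. Otherwise apply Theorem~\ref{thm:round} with $r=\lceil\log(4k)\rceil$. As $c_i(x)\le1\le\alpha$, a union bound shows that with probability at least $1/2$ all scaled costs are below $3r\alpha$. Repeat until this happens.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First test whether the edges on which all costs vanish contain an $s$-$t$ path. If they do not, then $\opt\ge c_{\min}$, where $c_{\min}$ is the least positive value of any $c_i(e)$. Run Corollary~\ref{cor:budget} for $\gs=c_{\min},2c_{\min},4c_{\min},\dots$ until it returns a path. This takes polynomially many trials and ends with $\gs\le2\,\opt$.
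\end{proof}

\section{\texorpdfstring{The $\ell_p$-Shortest Path Problem}{The lp-Shortest Path Problem}}\label{sec:norms}

Let $c(\cP)=(c_1(\cP),\dots,c_k(\cP))$, and consider minimizing $\|c(\cP)\|_p$. For $p\ge\log k$, the $\ell_p$-norm and the $\ell_\infty$-norm differ by a factor of at most $2$, so Theorem~\ref{thm:main} applies. This section handles the remaining range.

\begin{theorem}\label{thm:lp}
Given a rational $p\in[1,\log k]$, an algorithm with expected polynomial running time finds, with probability at least $1/2$, an $s$-$t$ path whose $\ell_p$-cost is within a factor
\[
O\bigl(p\,(\log^4n\,\log\log n\,\log k)^{1-1/p}\bigr)
\]
of the optimum.
\end{theorem}

\begin{proof}
Build $D$ for a guess $\gs$ of the optimum, and let $J=\lceil\log k\rceil$. We look for a unit $s$-$t$ flow $x$ and $s$-$t$ flows $x^{ij}$, for $i\in[k]$ and $0\le j\le J$, such that:
\begin{itemize}
\item $\sum_jx^{ij}=x$ for each $i$;
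\item $x^{ij}$ vanishes on edges with $c_i(e)>2^{-j}$, and $c_i(x^{ij};S)\le2^{-j}x^{ij}(\dout(S))$ for all sets $S$ that avoid $V_L$;
\item $\sum_{i,j}2^{-\lfloor jp\rfloor}|x^{ij}|\le2^{\lceil p\rceil+2}$.
\end{itemize}
As in Observation~\ref{obs:basic}(d), this is an LP of polynomial size.

Suppose that a path $\cP^*$ has $\|c(\cP^*)\|_p\le1$ after scaling. For each $i$, let $x^{ij}$ be its indicator vector for the largest $j\le J$ with $c_i(\cP^*)\le2^{-j}$, and let the other $x^{ij}$ be zero. This $j$ satisfies $2^{-j}\le\max\{2c_i(\cP^*),1/k\}$. So the sum in the last constraint is at most $2(2^p+1)$, and the LP is feasible. By doubling, as in the proof of Theorem~\ref{thm:main}, we find a feasible guess that is at most twice the optimum.

Define new costs $c_{ij}(e)=2^jc_i(e)x^{ij}_e/x_e\in[0,1]$ on the support of $x$, and zero elsewhere. Then $x$ satisfies \eqref{cutlp} for these costs, and $c_{ij}(x)\le|x^{ij}|$. On the support of $x$ we have $c_i=\sum_j2^{-j}c_{ij}$. Apply Theorem~\ref{thm:round} to the new costs. Splitting the range of $c_{ij}(\cP)$ at the multiples of $3\alpha$ gives
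\[
\E\bigl[\mathbf 1_\cE\,c_{ij}(\cP)^p\bigr]\le(3\alpha)^{p-1}c_{ij}(x)\Bigl(1+3\sum_{r\ge1}(r+1)^p2^{-r}\Bigr)\le(C'p)^p\alpha^{p-1}|x^{ij}|
\]
for an absolute constant $C'$. By convexity, $c_i(\cP)^p\le(J+1)^{p-1}\sum_j2^{-jp}c_{ij}(\cP)^p$. Therefore
\[
\E\bigl[\mathbf 1_\cE\,\|c(\cP)\|_p^p\bigr]\le(C'p)^p\bigl((J+1)\alpha\bigr)^{p-1}2^{\lceil p\rceil+2}.
\]
With probability at least $1/2$, the event $\cE$ occurs and $\|c(\cP)\|_p^p$ is at most four times this bound.
\end{proof}

\section{Robust Bipartite Perfect Matching}\label{sec:matching}

Here we are given a bipartite graph on $n$ vertices that has a perfect matching, together with $k$ nonnegative cost functions. We want a perfect matching $\cM$ minimizing $\max_ic_i(\cM)$. The approach of augmenting along many paths at once by means of a robust path algorithm is due to Bamas, Li and Rohwedder~\cite{BLR}. We give the argument in the form that we need.

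\begin{theorem}\label{thm:matching}
Robust bipartite perfect matching has an $O(\log^9n\,(\log\log n)^2\log^2(nk))$-approximation that runs in expected polynomial time.
\end{theorem}

\begin{proof}
By doubling, it suffices to do the following after scaling: find a perfect matching with all costs within the stated bound, or report correctly that no perfect matching $\cM^*$ has all costs at most $1$.

Start with $\cM=\emptyset$. Suppose that $\cM$ leaves $d\ge1$ vertices unmatched on each side. Direct the edges outside $\cM$ from left to right, keeping their costs. Direct the edges of $\cM$ from right to left, with cost zero. Take $d$ copies of this digraph and new vertices $z_0,\dots,z_d$. Add edges from $z_{l-1}$ to the unmatched left vertices of copy $l$, and from the unmatched right vertices of copy $l$ to $z_l$. These edges have cost zero in $c_1,\dots,c_k$. For each original vertex $v$, add a cost function that is $1$ on all edges entering a copy of $v$ and zero elsewhere.

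If $\cM^*$ exists, then $\cM\triangle\cM^*$ contains $d$ vertex-disjoint augmenting paths. They form a $z_0$-$z_d$ path with all $k+n$ costs at most $1$. Apply Corollary~\ref{cor:budget} with $\gs=1$. The graph has $O(n^2)$ vertices, so the guarantee is $\Gamma=O(\log^4n\log\log n\log(nk))$. If the algorithm reports failure, then $\cM^*$ does not exist. Otherwise we get $d$ augmenting paths. Their total cost is at most $\Gamma$ in each scenario, and each vertex lies on at most $\Gamma$ of them.

Sending $1/\Gamma$ along each path gives a flow of value $d/\Gamma$ that respects unit vertex capacities. By integrality of maximum flows, the union of the paths contains at least $d/\Gamma$ vertex-disjoint augmenting paths. Augment along them. Each cost of $\cM$ grows by at most $\Gamma$, and $d$ shrinks by a factor $1-1/\Gamma$. After $O(\Gamma\log n)$ rounds, $\cM$ is perfect and all its costs are $O(\Gamma^2\log n)$.
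\end{proof}

\section{Conclusion}

We gave a polynomial-time polylogarithmic approximation for robust $s$-$t$ path on all directed graphs, and extended it to $\ell_p$-shortest path and to robust bipartite perfect matching. The method is to round \eqref{cutlp} by building conditional flows only when the recursion needs them.

The best exponent remains open. For $k$ polynomial in $n$, our ratio is $\widetilde O(\log^5n)$, while the hardness bound of~\cite{CMM} is $\widetilde\Omega(\log^2n)$, with both tildes hiding powers of $\log\log n$. Our loss comes from the $O(\log^2n)$ splits on a branch of the recursion, each of which adds $\widetilde O(\log^2n)$ sheets. We do not know whether the ratio $O(\log n\log k)$ can be reached in polynomial time, nor the exact integrality gap of \eqref{cutlp}.

\end{document}
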